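# Stable hydrodynamics implies cutoff and Gaussian steady states for reaction–diffusion lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lattice gases with finitely many species, fast stirring, arbitrary local reactions and possibly boundary reservoirs, in any dimension $d$. Suppose that the hydrodynamic equation has a globally attracting, linearly stable steady state, and that noise enters through the bulk or the boundary. We prove that the invariant measure has Gaussian fluctuations, and that the dynamics has total variation cutoff at time $\frac{d}{2\lambda}\log N$, where $\lambda$ is the decay rate of the linearized equation. When the leading eigenvalue is simple, we find the cutoff profile. No attractiveness, reversibility or smallness is assumed. In particular, this settles the open problem of cutoff for the Glauber–Exclusion process in dimensions $d\ge3$. We also prove the hydrostatic limit for the sterile insect model of Mourragui, Saada and Velasco, for all parameters and all boundary regimes.

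## 1. Introduction

### 1.1 The model

Fix a finite set $E$ with at least two elements, $d\ge1$ and $D>0$. We consider two geometries:

- the torus $\Lambda=(\mathbb Z/N\mathbb Z)^d$, with $\Omega=\mathbb T^d$;
- the cylinder $\Lambda=\{-N,\dots,N\}\times(\mathbb Z/N\mathbb Z)^{d-1}$, with $\Omega=(-1,1)\times\mathbb T^{d-1}$.

The process on $E^\Lambda$ has semigroup $P_t$ and generator
$$\mathcal Lf(\eta)=DN^2\sum_{\{x,y\}:\,x\sim y}[f(\eta^{xy})-f(\eta)]+\sum_{x\in\Lambda,\,a\in E}\big(c_x(\eta,a)+\kappa(x)b_a(x/N)\big)[f(\eta^{x,a})-f(\eta)].$$
Here $\eta^{xy}$ exchanges the values at $x$ and $y$, and $\eta^{x,a}$ sets the value at $x$ to $a$.

The reaction rate $c_x(\eta,a)\ge0$ is a fixed function of $a$ and of the values in the window $x+W$, where $W$ is a finite cube centred at $0$. If the window leaves $\Lambda$, any uniformly bounded rates depending on the part inside $\Lambda$ are allowed. The reservoir rate is $\kappa=N^{2-\theta_\pm}$ on the faces $x_1=\pm N$, with $\theta_\pm\ge0$, and $\kappa=0$ elsewhere. The boundary datum $b$ is a smooth, strictly positive probability vector on $\partial\Omega$.

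Identify $a\in E$ with a basis vector of $\mathbb R^E$, and let $\mathbb R_0^E$ be the space of vectors with zero sum. A *profile* is a measurable map from $\Omega$ to the probability vectors. Divide $\Omega$ into congruent cells indexed by $\Lambda$, each of volume $1/n$, so that $n\sim N^d$. Functions on $\Lambda$ become step functions, and configurations become profiles. Write $\langle\varphi,\rho\rangle=\int_\Omega\varphi\cdot\rho$. For bounded measurable $\varphi:\Omega\to\mathbb R_0^E$, put $Y_\varphi(\eta)=n\langle\varphi,\eta\rangle$.

For a local function $f$, let $\tilde f(\rho)$ be its mean when the sites are independent with law $\rho$. Let $j_{aa'}(\rho)$ be this mean for the bulk rate $1_{\{\eta(0)=a\}}c_0(\eta,a')$, and put $F(\rho)=\sum_{a,a'}j_{aa'}(\rho)(a'-a)$. The hydrodynamic equation is
$$\partial_t\rho=D\Delta\rho+F(\rho).\tag{1.1}$$
On a face with exponent $\theta$, the boundary condition is $\rho=b$ if $\theta<1$, $D\partial_\nu\rho=b-\rho$ if $\theta=1$, and $\partial_\nu\rho=0$ if $\theta>1$. Let $\Phi_t$ be the flow of (1.1) on profiles. We make two assumptions.

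**(N) Noise.** Either the rates $c_x(\eta,a)$, $a\ne\eta(x)$, are bounded below by a positive constant, or some face has $\theta\le1$.

**(S) Stability.** There is a stationary profile $\bar\rho$ such that $\Phi_t\rho\to\bar\rho$ in $L^1$ for every profile $\rho$. The operator $A=D\Delta+F'(\bar\rho)$ on $L^2(\Omega;\mathbb R_0^E)$, with homogeneous boundary conditions, satisfies $\lambda:=-\max\operatorname{Re}\operatorname{spec}A>0$.

Let $\ell+1$ be the largest size of a Jordan block of $A$ on the line $\operatorname{Re}z=-\lambda$. Put
$$\gamma(t)=(1+t)^\ell e^{-\lambda t},\qquad t_N=\frac d{2\lambda}\log N.$$

### 1.2 Results

For a function $g$ on $E^\Lambda$, define $\nabla_xg(\eta)\in\mathbb R_0^E$ and $\operatorname{Lip}g$ by
$$\nabla_x^ag(\eta)=g(\eta^{x,a})-\frac1{|E|}\sum_{a'}g(\eta^{x,a'}),\qquad \operatorname{Lip}g=\max_{x,\eta}|\nabla_xg(\eta)|.$$
The variance predicted by fluctuating hydrodynamics is $\mathcal V(\varphi)=\int_0^\infty\mathcal E(e^{tA^*}\varphi)\,dt$, where
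$$\mathcal E(\psi)=\sum_{a,a'}\Big[\int_\Omega\Big(D\bar\rho_a\bar\rho_{a'}|\nabla(\psi_a-\psi_{a'})|^2+j_{aa'}(\bar\rho)(\psi_a-\psi_{a'})^2\Big)+\int_{\text{faces with }\theta=1}\bar\rho_ab_{a'}(\psi_a-\psi_{a'})^2\Big].$$

**Theorem 1.** *Assume (N) and (S). For large $N$ there is a unique invariant law $\pi$, and the following hold.*

*(a) Contraction. For every $\lambda'<\lambda$ there is $C$ such that, for large $N$, all $g$ and all $t\ge0$,*
$$\operatorname{Lip}P_tg\le Ce^{-\lambda't}\operatorname{Lip}g.$$

*(b) Hydrostatics. We have $\|\mathbb E_\pi\eta-\bar\rho\|_1\le CN^{-c}$. For all $g$ and $u>0$,*
$$\pi\big(|g-\pi(g)|>u\sqrt n\operatorname{Lip}g\big)\le Ce^{-cu}.$$

*(c) Fluctuations. Under $\pi$, $n^{-1/2}(Y_\varphi-\pi(Y_\varphi))$ converges in law to $\mathcal N(0,\mathcal V(\varphi))$ for every bounded $\varphi$.*

*(d) Cutoff. For $\varepsilon\in(0,1)$, the worst-case total variation mixing time satisfies*
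$$t_N-C_\varepsilon\le t_{\rm mix}(\varepsilon)\le t_N+C_\varepsilon+C\ell\log\log N.$$

*(e) Profile. Suppose that $-\lambda$ is an algebraically simple eigenvalue, and the only eigenvalue with real part $-\lambda$. Choose $Au_*=-\lambda u_*$ and $A^*\psi=-\lambda\psi$ with $\langle\psi,u_*\rangle=1$. Set*
$$I(\rho)=\lim_{t\to\infty}e^{\lambda t}\langle\psi,\Phi_t\rho-\bar\rho\rangle,\qquad\Theta=\sup\{\langle\varphi,u_*\rangle:\mathcal V(\varphi)\le1\}.$$
*Then $I\not\equiv0$ and $0<\Theta<\infty$. For each $s\in\mathbb R$, uniformly in $\eta$,*
$$\|P_{t_N+s}(\eta,\cdot)-\pi\|_{\rm TV}=\operatorname{erf}\Big(\frac{\Theta\,|I(\eta)|\,e^{-\lambda s}}{\sqrt8}\Big)+o(1).$$

For example, take $E=\{0,1\}$ on the torus with positive rates. This is the Glauber–Exclusion process of De Masi, Ferrari and Lebowitz [4]. By the comparison principle, (S) says that the scalar reaction term has a unique zero, with derivative $-\lambda<0$ there. This is the full high-temperature regime, and all five conclusions hold in it.

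Our second result concerns the sterile insect model of [14]. It lives on the cylinder, with $E=\{0,1,2,3\}$ standing for empty, wild, sterile and both. Its reactions are:

- $0\to1$ and $2\to3$ at rate $\lambda_1n_1+\lambda_2n_3$, where $n_i$ is the number of neighbours in state $i$;
- $0\to2$ and $1\to3$ at rate $r$;
- $1\to0$, $2\to0$, $3\to1$ and $3\to2$ at rate $1$.

**Theorem 2.** *Let $D,r,\lambda_1,\lambda_2>0$ be arbitrary.*

*(a) If $\min\theta_\pm\le1$, then (N) and (S) hold. Hence the stationary profile is unique and Theorem 1 applies.*

*(b) Suppose $\min\theta_\pm>1$, and put $\mathcal R=2d(\lambda_1+r\lambda_2)/(1+r)$. Under $\pi$, the configuration converges weakly, in probability, to the constant profile $\rho_*$ in which wild and sterile insects are present independently, with probabilities $(1-1/\mathcal R)_+$ and $r/(1+r)$.*

In (b) the profile with no wild insects is always stationary. The particle system rejects it when $\mathcal R>1$, however large $\theta_\pm$ are.

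### 1.3 Previous work

*Hydrostatics.* Mourragui, Saada and Velasco [14] proved the hydrostatic limit for the sterile insect model when $D\ge1$, $r+1>2d(\lambda_1-\lambda_2)$ and $2d\lambda_2<1$, with variants in some boundary regimes. For other parameters they left open both the limit and the uniqueness of the stationary profile.

*Stationary fluctuations.* Gonçalves, Jara, Marinho and Menezes [6] proved a central limit theorem for the steady state of a particular two-state reaction–diffusion model on the torus, for $d\le3$ and under a smallness condition. For boundary-driven exclusion without reactions, see [9].

*Mixing.* Tanaka and Tsunoda [17] proved $O(\log N)$ mixing for attractive Glauber–Exclusion processes with a strictly convex potential. The best previous result is due to Tran [19]. For attractive two-state models on the torus at high temperature, he proved cutoff with window $O(\log\log N)$ when $d\le2$. For $d\ge3$ he obtained bounds that differ by a factor $d$, and stated cutoff as an open problem. Some stability assumption is necessary, since bistable models can mix exponentially slowly [20].

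Exclusion without reactions is better understood. Cutoff is known with reversible reservoirs [15], with non-reversible reservoirs on a segment [18], and on tori [2, 7, 8]. The preprint [1] treats profiles with reservoirs, and [16] gives bounds on general graphs. Our claims of novelty concern systems with reactions.

### 1.4 Method

Without attractiveness, discrepancies can multiply under the basic coupling even when (1.1) is stable. We therefore show that their effects cancel. After a short time, the gradient $\nabla_xP_tg$ of an arbitrary function varies slowly in $x$. It then evolves by the adjoint of the linearized equation.

To prove the slow variation, we postpone sampling some of the values in the system and hide a discrepancy among the unsampled particles. The key estimate, Lemma 6, shows that its position spreads out even given the whole visible history.

Several ideas are borrowed. Exploiting updates that ignore the configuration is in the spirit of information percolation [11, 19]. Conditioning on unlabelled trajectories underlies Morris's chameleon process [13]. The comparison in Lemma 6 is modelled on Liggett's inequality [10, Proposition VIII.1.7]. Lemma 3 is a computation of Bakry–Émery type, and the backward branching construction comes from [4, 5].

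**Conventions.** Constants $C,c>0$ may change from line to line and do not depend on $N$, which is large. We write $|v|_p$ for the unnormalized $\ell^p(\Lambda)$ norm and $\|v\|_p$ for the $L^p(\Omega)$ norm. The symbol $N^{-\infty}$ denotes a quantity that is $O(N^{-k})$ for every $k$, uniformly in the parameters. An event holds *w.o.p.* if it has probability $1-N^{-\infty}$. Finally, $\Gamma(g)=\mathcal L(g^2)-2g\mathcal Lg$.

## 2. Preliminaries

In this section, (S) is used only in Lemma 2. Neither (N) nor the positivity of $b$ is used.

### 2.1 One particle

Let $\Delta_Nf(x)=N^2\sum_{y\sim x}(f(y)-f(x))$, $p_t=e^{tD\Delta_N}$ and $S_t^N=e^{t(D\Delta_N-\kappa)}$. These operators act on $L^2(\Omega)$ after averaging over cells. Let $S_t$ be the continuum heat semigroup with the homogeneous boundary conditions.

**Lemma 1.** *Let $0<t\le1$.*

*(a) $S_t^N(x,y)\le p_t(x,y)\le Ct^{-d/2}/n$. For $x\sim y$, $|p_tf(x)-p_tf(y)|\le C(1+N^2t)^{-1/2}\|f\|_\infty$.*

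*(b) $|S_t^N(1_x-1_y)|_2\le Ct^{-C}n^{-1/2}|x-y|/N$. If $z$ lies on a face with $\theta<1$, then $|S_t^N1_z|_2\le Ct^{-C}n^{-1/2}N^{\theta-1}$.*

*(c) $\|S_t^N-S_t\|_{2\to2}\le Ct^{-C}N^{-c}$. Each product eigenfunction of $D\Delta_N-\kappa$ converges to its continuum counterpart, uniformly and together with its difference quotients.*

*(d) If some face has $\theta\le1$, then $\lim_N\max S_t^N1=\max S_t1<1$.*

*Proof.* Part (a) is standard. The operator $D\Delta_N-\kappa$ is a sum of one-dimensional operators. A normalized one-dimensional eigenfunction $f$ with eigenvalue $-\mu$ satisfies $|\Delta_Nf|=\mu|f|/D$ away from the endpoints. The discrete Sobolev inequality, followed by the equation at an endpoint $z$, gives
$$\|f\|_\infty+N\max_{x\sim y}|f(x)-f(y)|\le C(1+\mu),\qquad\kappa(z)|f(z)|\le CN(1+\mu)^2.\tag{2.1}$$
Since $\operatorname{tr}S_t^N\le Ct^{-d/2}$, spectral expansion gives (b).

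It suffices to prove (c) in one dimension, and the circle is explicit. On the interval, $(1-D\Delta_N+\kappa)^{-1}$ has kernel $h_-(x\wedge y)h_+(x\vee y)$ divided by a Wronskian. Here $h_\pm$ is the combination of hyperbolic functions that satisfies the boundary condition at the corresponding end. Its value and inward difference quotient there are proportional to $(D,N^{1-\theta}+N^{-1})$. This direction converges to the continuum one at rate $N^{-c}$, and the limiting Wronskian is nonzero. So the resolvents converge in norm at rate $N^{-c}$.

Now apply to the resolvents the function $u\mapsto e^{t-t/u}$. Its $C^2[0,1]$ norm, and hence its operator Lipschitz norm, is at most $Ct^{-C}$. This gives the semigroup bound. The eigenvalues on the interval are simple, so the eigenfunctions converge in $L^2$. Their bounded second differences upgrade this to the stated convergence.

Part (d) follows from (b), (c) and the strong maximum principle. ∎

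### 2.2 The hydrodynamic flow

Let $\beta$ be smooth on $\overline\Omega$, equal to $b$ on the faces, and independent of the first coordinate near them. On the torus take $\beta=0$. Then $\rho_t=\Phi_t\rho$ is the solution of
$$\rho_t-\beta=S_t(\rho-\beta)+\int_0^tS_{t-s}\big(D\Delta\beta+F(\rho_s)\big)\,ds.\tag{2.2}$$
It remains a profile, because $\sum_aF_a=0$ and $F_a(\rho)\ge-C\rho_a$.

Let $U_t(\rho)$ be the solution operator of $\partial_tv=D\Delta v+F'(\Phi_t\rho)v$. If $\rho+v$ is also a profile, Gronwall's inequality gives
$$\|\Phi_t(\rho+v)-\Phi_t\rho-U_t(\rho)v\|_\infty\le Ce^{Ct}\|v\|_\infty^2.$$

**Lemma 2.** *For $t>0$, $\Phi_t$ is continuous from the weak topology on profiles to $L^\infty$. Under (S), uniformly in $\rho$ and for $p\in\{1,\infty\}$,*
$$\|U_t(\rho)\|_{p\to p}\le C\gamma(t),\qquad\|\Phi_t\rho-\bar\rho\|_\infty\le C\gamma(t)\|\rho-\bar\rho\|_\infty.$$
*If $\rho\to\bar\rho$ weakly, then $\|U_t(\rho)^*-e^{tA^*}\|_{\infty\to1}\to0$, locally uniformly in $t$.*

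*Proof.* Compactness of $S_t$ and Gronwall's inequality give continuity from the weak topology to $L^1$. Differences of solutions, and solutions of the linearized equation, are dominated by $Ce^{Ct}S_t$ applied to their initial absolute value. Since $S_t$ maps $L^1$ to $L^\infty$, the first claim follows.

The semigroup $e^{tA}$ is compact and analytic, so $\|e^{tA}\|_{2\to2}\le C\gamma(t)$. The same domination extends this bound to $L^1$ and $L^\infty$. By linearized stability, an $L^\infty$ neighbourhood of $\bar\rho$ is attracted at rate $e^{-\lambda t/2}$. The set of profiles is weakly compact, so (S) and continuity give $\|\Phi_t\rho-\bar\rho\|_\infty\le Ce^{-\lambda t/2}$ for all $\rho$.

Now use
$$U_t(\rho)=e^{tA}+\int_0^te^{(t-s)A}\big(F'(\Phi_s\rho)-F'(\bar\rho)\big)U_s(\rho)\,ds.\tag{2.3}$$
Since $\gamma(t-s)\gamma(s)\le(1+s)^\ell\gamma(t)$, Gronwall's inequality bounds $U_t$. Integrating along the segment from $\bar\rho$ to $\rho$ bounds $\Phi_t\rho-\bar\rho$. The last claim follows from (2.3) by dominated convergence. ∎

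### 2.3 An energy estimate

We construct the process from Poisson clocks. An edge clock exchanges two particles. A reservoir clock replaces a particle by a new one. Each site also has a reaction clock of a fixed large rate $K$. When it rings, the site is updated using its window and an independent uniform variable.

The *cloud* of $x$ is the set of sites at time $t$ that the initial value at $x$ can influence. The set $\mathcal D_y$ consists of the initial sites on which $\eta_t(y)$ can depend. Both are determined by the clocks. Their sizes are dominated by branching processes with bounded rates and offspring. They therefore have second moments at most $Ce^{Ct}$, and exponential tails for $t\le1$. In particular,
$$\operatorname{Lip}P_tg\le Ce^{Ct}\operatorname{Lip}g.$$

**Lemma 3.** *Suppose that $\operatorname{Lip}g_t\le M$ and $\operatorname{Lip}((\partial_t-\mathcal L)g_t)\le M$ for $0\le t\le T$. Then, for any initial law,*
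$$\int_0^T\mathbb E\,\Gamma(g_{T-s})(\eta_s)\,ds\le C\,\mathbb E\sum_x|\nabla_xg_0(\eta_T)|^2+CM\int_0^T\mathbb E\sum_x|\nabla_xg_{T-s}(\eta_s)|\,ds.$$

*Proof.* Put $G_t(\eta,x)=\nabla_xg_t(\eta)$. Let $\tilde{\mathcal L}$ generate the process together with a marker $x$ carried by the stirring, and let $\tilde\Gamma$ be its carré du champ.

The stirring parts of $\mathcal L$ and $\tilde{\mathcal L}$ are exactly intertwined by $\nabla$. Reservoirs away from $x$, and reactions whose window avoids $x$, commute with $\nabla_x$. The reservoir at $x$ contributes $-\kappa(x)G$. The boundedly many remaining reactions contribute $O(M)$. Thus
$$\partial_tG=(\tilde{\mathcal L}-\kappa(x))G+O(M).$$
Since $\sum_x\tilde{\mathcal L}H(\eta,x)=\mathcal L\sum_xH(\eta,x)$ for every $H$,
$$\frac d{ds}\mathbb E\sum_x|G_{T-s}(\eta_s,x)|^2=\mathbb E\sum_x\big[\tilde\Gamma(G)+2\kappa|G|^2+O(M|G|)\big].$$
For $x\sim y$ we have the identity
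$$g(\eta^{xy})-g(\eta)=(\eta(x)-\eta(y))\cdot\big(G(\eta^{xy},y)-G(\eta,x)\big).$$
Hence $\Gamma(g)\le C\sum_x[\tilde\Gamma(G)+\kappa|G|^2+M|G|]$. Integrating in $s$ finishes the proof. ∎

Take $g_t=P_tg$, and use the Efron–Stein inequality for the initial condition. For every product initial law we obtain
$$\operatorname{Var}g(\eta_t)\le Ce^{Ct}n(\operatorname{Lip}g)^2.\tag{2.4}$$

We also use the martingale John–Nirenberg inequality [3]. It states that if $|\Delta M|\le B$ and $\mathbb E[(M_\infty-M_T)^2\mid\mathcal F_T]\le B^2$ for all stopping times $T$, then
$$\mathbb P(|M_\infty-M_0|>uB)\le Ce^{-cu}.\tag{2.5}$$

### 2.4 A quantitative hydrodynamic limit

Partition $\Lambda$ into boxes with sides comparable to $N^{3/4}$, and let $\Pi$ denote averaging over these boxes. For a local function $f$, let $f_x$ be its translate to $x$. Sums over $x$ omit the translates that leave $\Lambda$.

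**Lemma 4.** *Let $\eta_0$ have independent coordinates with means $\rho$, and put $m_t=\mathbb E\eta_t$. For each local $f$,*
$$\|m_t-\Phi_t\rho\|_1+\mathbb E\|\Pi(\eta_t-m_t)\|_1+\frac1n\sum_x|\mathbb Ef_x(\eta_t)-\tilde f(m_t(x))|\le Ce^{Ct}(1+t^{-C})N^{-c}.$$

*Proof.* The bound on the second term follows from (2.4).

For the third term, let $\sigma=N^{-1/2}\le t$, and let $x$ be at distance at least $N^{7/8}$ from the boundary. We may assume $f_x=\prod_i1_{\{\eta(x_i)=a_i\}}$. Condition on $\eta_{t-\sigma}=\zeta$, and trace the sites $x_i$ backwards along their stirring paths $X^i$. Except with probability $O(\sigma)$, these paths meet no reaction or reservoir ring.

Put $h_s^i=p_s1_{\{\zeta=a_i\}}$. The drift of $\prod_ih^i_{\sigma-s}(X_s^i)$ comes only from adjacent pairs $X^i\sim X^j$. Each such pair contributes at most
$$DN^2\,|h^i(X^i)-h^i(X^j)|\,|h^j(X^i)-h^j(X^j)|.\tag{2.6}$$
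Liggett's inequality states that $\mathbb P(X_s^i,X_s^j\in B)\le\mathbb P(X_s^i\in B)\mathbb P(X_s^j\in B)$ for every set $B$. Summing over edges $B$ gives $\mathbb P(X_s^i\sim X_s^j)\le C(1+N^2s)^{-1/2}$. By Lemma 1(a), the expected total drift is at most
$$C\int_0^\sigma\frac{N^2\,ds}{(1+N^2s)^{1/2}(1+N^2(\sigma-s))}\le CN^{-1/2}.$$
Consequently
$$\mathbb E[f_x(\eta_t)\mid\zeta]=\tilde f(p_\sigma\zeta(x))+O(N^{-1/2}).$$
The variable $p_\sigma\zeta(x)$ has mean $m_t(x)+O(\sigma)$. By (2.4), its variance is at most $Ce^{Ct}\sigma^{-d}/n$. This bounds the third term by $Ce^{Ct}N^{-c}$ for $t\ge\sigma$.

It follows that
$$\partial_t(m-\beta)=(D\Delta_N-\kappa)(m-\beta)+D\Delta_N\beta+F(m)+\text{error},$$
where the time integral of the $L^1$ norm of the error is at most $Ce^{Ct}N^{-c}$. Compare the Duhamel formula for this equation with (2.2). Use Lemma 1(c), together with the trivial bound $\|S_s^N-S_s\|\le2$ for very small $s$. Gronwall's inequality then bounds the first term. ∎

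## 3. Smoothing

Assume (N) throughout Sections 3–6.

### 3.1 The veiled dynamics

In the first case of (N), choose a small $\kappa_0>0$ and subtract $\kappa_0/|E|$ from the reaction rates. In compensation, give each site a clock of rate $\kappa_0$ that replaces its particle by one with a uniform value. In the second case put $\kappa_0=0$. Call these clocks and the reservoir clocks *sources*. Since $b$ is bounded below, there is $\delta_0>0$ such that every source can be realized so as to write a uniform value with probability at least $\delta_0$.

In the *veiled dynamics* we postpone sampling these uniform values, and the source writes a star $*$ instead. When the reaction clock at $x$ rings, all particles in $x+W$ are *read*: each star among them receives an independent uniform value. Then $x$ is updated. For the purpose of reading, windows wrap around in the first coordinate, so that every site is read at rate $K|W|$. A tagged particle is *alive* until it is read or replaced.

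Identify $*$ with the uniform probability vector. Extend every function $g$ to $(E\cup\{*\})^\Lambda$ by averaging over independent uniform values at the stars. Each move above commutes with this averaging. So unveiling all stars at time $t$ gives the original process, and $P_tg(\eta)=\mathbb E_\eta g(\eta_t)$ for every veiled $\eta$.

The bounds on clouds and on $\mathcal D_y$ still hold, and $\operatorname{Lip}g$ is unchanged. For $a,a'\in E\cup\{*\}$,
$$g(\eta^{x,a})-g(\eta^{x,a'})=(a-a')\cdot\nabla_xg(\eta).$$

Let $\xi(\eta)$ be the set of stars. Define
$$\operatorname{Av}g=\max_\eta\Big(\frac1n\sum_{x\in\xi(\eta)}|\nabla_xg(\eta)|^2\Big)^{1/2},\qquad\varrho(\eta)=1-\max_xS^N_{1/N}1_{\xi(\eta)^c}(x).$$
The gradients at the stars are the orthogonal first-order projections of $g$ onto the independent unsampled values. Bessel's inequality therefore gives
$$\operatorname{Av}g\le Cn^{-1/2}\|g\|_\infty.\tag{3.1}$$
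The number $\varrho$ measures the smallest local density of stars. Changing one site changes it by at most $CN^{-1/2}$. Put $s_0=\min(1,1/(2K|W|))$.

**Lemma 5.** *(a) For each $s\in[1/N,s_0]$, w.o.p. $\varrho(\eta_s)\ge\delta_0\varrho(\eta_0)/2-N^{-1/8}$.*

*(b) For each fixed $s>0$ there is $p(s)>0$ such that, for each $t\ge s$ and each $\eta_0$, w.o.p. $\varrho(\eta_t)\ge p(s)$.*

*Proof.* Let $\xi_s^\circ$ be the set of stars when reaction clocks are ignored, and put $h_s(x)=\mathbb P(x\notin\xi_s^\circ)$. Tracing a site backwards gives
$$1-h_s\ge\delta_0\big(1-e^{-\kappa_0s}S_s^N1_{\xi(\eta_0)^c}\big).$$
This is at least $\delta_0\varrho(\eta_0)$ for $s\ge1/N$. For fixed $s$ it is bounded below, by (N) and Lemma 1(d). By the Markov property, it remains to show that for $s\le s_0$, w.o.p.
$$\varrho(\eta_s)\ge\tfrac12\min(1-h_s)-N^{-1/8}.\tag{3.2}$$

The functions $B\mapsto\mathbb P(B\cap\xi_s^\circ=\emptyset)$ solve a closed linear system with nonnegative off-diagonal coefficients. The products $\prod_Bh_s$ solve the same system with the additional nonnegative term
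$$DN^2\sum_{\{x,y\}\subset B,\ x\sim y}(h_s(x)-h_s(y))^2\prod_{B\setminus\{x,y\}}h_s.$$
Hence $\mathbb P(B\cap\xi_s^\circ=\emptyset)\le\prod_Bh_s$. Expanding the exponential moment shows that Hoeffding's upper tail bound applies to $\sum_yw_y1_{\{y\notin\xi_s^\circ\}}$ for weights $w_y\ge0$. Take $w=S^N_{1/N}(x,\cdot)$, so that $\sum w_y\le1$ and $\sum w_y^2\le CN^{-1/2}$. W.o.p., the weight of $\xi_s^\circ$ is at least $\sum w_y(1-h_s(y))-N^{-1/7}$.

Now condition on the stirring and the sources. For a fixed offset $z\in W$, different particles are read through offset $z$ independently, each with probability at most $Ks\le1/(2|W|)$. Apply Hoeffding's inequality for each $z$. W.o.p., reading removes at most half the weight of $\xi_s^\circ$, plus $CN^{-1/7}$. A union bound over $x$ gives (3.2). ∎

### 3.2 A tagged star spreads out

Give each edge two independent clocks of rate $DN^2$. The *hidden* clock is used when both endpoints carry stars, and the *visible* clock is used otherwise. This does not change the law of the stirring. Let $\mathcal F$ be generated by everything except the hidden clocks. The veiled process is $\mathcal F$-measurable.

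For $x\in\xi(\eta_0)$, let $q_t(x,y)$ be the probability, given $\mathcal F$, that the star starting at $x$ is alive and at $y$ at time $t$. For $v$ supported on $\xi(\eta_0)$, put $v_t=\sum_xv(x)q_t(x,\cdot)$.

The vector $v_t$ evolves by the heat equation along edges joining two stars. It is permuted by visible exchanges, and set to zero wherever a particle is read or replaced. Thus $q_t$ is doubly substochastic, and $|v_t|_1$ and $|v_t|_2$ are nonincreasing. Also $\mathbb Ev_t=\hat S_tv$, where
$$\hat S_t=e^{t(D\Delta_N-\hat\kappa)},\qquad\hat\kappa=\kappa+\kappa_0+K|W|.$$

**Lemma 6.** *For $2t\ge1/N$,*
$$\mathbb E|v_{2t}|_2^2\le\big(1-\tfrac12\varrho(\eta_0)\big)|v|_2^2+|S_t^Nv|_2^2.$$

*Proof.* Write $\xi=\xi(\eta_0)$ and $k_t(x,y)=\mathbb E\sum_zq_t(x,z)q_t(y,z)$. We claim that
$$k_t(x,y)\ge\hat S_{2t}(x,y)\qquad(x,y\in\xi).\tag{3.3}$$
Run two tagged stars $X,X'$ from $x,y$, with the same $\mathcal F$ and independent hidden clocks. Then $k_t(x,y)$ is the probability that both are alive at time $t$ and $X_t=X_t'$.

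Let $h_s=\hat S_{2(t-s)}$. This kernel is nonnegative, positive semidefinite, and space-time harmonic for two independent killed walks. We compare the drift of $h_s(X_s,X_s')$ with the drift for independent walks.

- If $X\ne X'$, each walk crosses each incident edge at rate $DN^2$. They never jump together, because an edge joining them uses the hidden clocks.
- If $X=X'=w$, they jump independently to neighbouring stars, and together to any other neighbour $z$. Each such $z$ adds $DN^2[h(z,z)+h(w,w)-2h(w,z)]\ge0$ to the drift.
- The pair is killed at rate at most $\hat\kappa(X)+\hat\kappa(X')$.

So $h_s(X_s,X_s')1_{\{\text{both alive}\}}$ is a submartingale, which proves (3.3).

On $\xi\times\xi$, the matrix $k_t-\hat S_{2t}$ is symmetric with nonnegative entries. Its row sums are at most $1-\hat S_{2t}1_\xi$. Therefore
$$\mathbb E|v_{2t}|_2^2\le\mathbb E|v_t|_2^2\le\sum_x\big(1-\hat S_{2t}1_\xi(x)\big)v(x)^2+|\hat S_tv|_2^2.$$
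Jensen's inequality also gives $\mathbb E|v_{2t}|_2^2\le\sum_x\hat S_{2t}1(x)v(x)^2$. Average these two bounds and use $\hat S_{2t}1_{\xi^c}\le1-\varrho(\eta_0)$. ∎

**Lemma 7.** *Let $N^{-1/2}\le\tau\le1$ and $p\ge N^{-1/10}$. Suppose that, for each $s\in[\tau/2,\tau]$, w.o.p. $\varrho(\eta_s)\ge p$. Let $x,y\in\xi(\eta_0)$.*

*(a) $\mathbb E|q_\tau(x,\cdot)|_2^2\le Cp^{-C}\tau^{-d/2}/n$.*

*(b) If $v=1_x-1_y$ and $0<\sigma\le\tau/2$, then*
$$n\,\mathbb E|v_\tau|_2^2\le C(p\tau)^{-C}\Big(\frac{|x-y|^2}{N^2}+N^{-c}+\sqrt\sigma+\mathbb E|v_\sigma|_2^2\Big).$$

*Proof.* For $1\le k\le N^{1/5}$, put $u_k=\tau/(8k^2)$ and $\tau_k=\tau-2(u_1+\dots+u_k)$. Then $u_k\ge1/N$ and $\tau_k\ge\tau/2$. Apply Lemma 6 on each interval $[\tau_k,\tau_k+2u_k]$. For $|v|_1\le2$ this gives
$$\mathbb E|v_\tau|_2^2\le\sum_k(1-p/2)^{k-1}\,\mathbb E|S^N_{u_k}v_{\tau_k}|_2^2+N^{-\infty}.\tag{3.4}$$
By Lemma 1(a), $|S_u^Nv_s|_2^2\le Cu^{-d/2}/n$. This proves (a).

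For (b), fix $u=u_k$ and $s=\tau_k$. The process $t\mapsto S_u^N\hat S_{s-t}v_t$ is an $\ell^2$-valued martingale on $[0,s]$. We bound its squared initial norm and the expected sum of its squared jumps, using Lemma 1. Each bound below is to be multiplied by $Cu^{-C}/n$.

- The initial value contributes $|x-y|^2/N^2$.
- A visible exchange that moves a star from $z$ contributes $v(z)^2/N^2$. In total these contribute $\int_0^s\mathbb E|v_t|_2^2\,dt\le2\sigma+\mathbb E|v_\sigma|_2^2$.
- A reservoir ring at a site $z$ of a face with $\theta<1$ contributes $N^{-c}v(z)^2$. It lowers $|v_t|_2^2$ by $v(z)^2$, so the total is at most $2N^{-c}$.
- Any other killing deletes $v$ on a set $B$ with $|B|\le|W|$, and contributes $|v1_B|_2^2$. After time $\sigma$ these terms sum to at most $|v_\sigma|_2^2$.

Before time $\sigma$, the expected sum of the terms of the last kind is at most the expected number of the two tagged stars killed in that way. A walk lies on a face at time $t$ with probability at most $C(1+N^2t)^{-1/2}$. So this number is at most
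$$C\sigma+CN\int_0^\sigma(1+N^2t)^{-1/2}dt\le C\sqrt\sigma.$$
Inserting these bounds into (3.4) proves (b). ∎

### 3.3 Regularity of gradients

Let $\eta(x)=*$ and $\tau\le1$. Couple the processes $\eta_t$ and $\eta_t'$ started from $\eta$ and $\eta^{x,a}$. Until the particle from $x$ is read, they differ only at that particle. If it is replaced first, they coalesce. Hence
$$\nabla_x^aP_\tau g(\eta)=\mathbb E\sum_zq_\tau(x,z)\nabla_z^ag(\eta_\tau)+\mathbb E\big[g(\eta_\tau')-g(\eta_\tau);\ \text{read by time }\tau\big].\tag{3.5}$$
If $Z$ is the size of the cloud, then $\mathbb E[Z;\text{read by time }\tau]\le C\tau$. So the last term is $O(\tau\operatorname{Lip}g)$.

**Proposition 8.** *For each fixed $r\in(0,1]$,*
$$\operatorname{Lip}P_rg\le C_r\max_{s\le r}\operatorname{Av}P_sg+N^{-\infty}\operatorname{Lip}g.$$
*In particular, by (3.1), $\operatorname{Lip}P_rg\le C_rn^{-1/2}\|g\|_\infty$.*

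*Proof.* Let $\operatorname{Lip}_pg$ be the maximum of $|\nabla_xg(\eta)|$ over all $x$ and all $\eta$ with $\varrho(\eta)\ge p$.

Suppose that $p,\tau\ge N^{-1/20}$, $\tau\le s_0$ and $\varrho(\eta)\ge p$. In (3.5), w.o.p. $Z\le N^{1/4}$ and $\varrho(\eta_\tau)\ge\delta_0p/3$. On that event all configurations between $\eta_\tau$ and $\eta_\tau'$ have $\varrho\ge\delta_0p/4$. Bound the first term of (3.5) by Cauchy–Schwarz and Lemma 7(a). This gives
$$\operatorname{Lip}_pP_\tau g\le C(p\tau)^{-C}\operatorname{Av}g+C\tau\operatorname{Lip}_{\delta_0p/4}g+N^{-\infty}\operatorname{Lip}g.\tag{3.6}$$

Put $s=\min(r/2,s_0)$ and $g_j=P_{2^{-j}s}g$. Lemma 5(b) and the cloud bound give a constant $p_1>0$ such that
$$\operatorname{Lip}P_rg\le C\operatorname{Lip}_{p_1}g_0+N^{-\infty}\operatorname{Lip}g.$$
Let $p_j=(\delta_0/4)^{j-1}p_1$. For $j\le J=\lceil(\log N)^{2/3}\rceil$, apply (3.6) with $\tau=2^{-j}s$:
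$$\operatorname{Lip}_{p_j}g_{j-1}\le C^j\operatorname{Av}g_j+C2^{-j}\operatorname{Lip}_{p_{j+1}}g_j+N^{-\infty}\operatorname{Lip}g.$$
Iterate this inequality. The coefficients of the terms $\operatorname{Av}g_j$ are at most $C^j2^{-j(j-1)/2}$, which is summable. The remainder has coefficient $C^J2^{-J(J+1)/2}=N^{-\infty}$. ∎

**Proposition 9.** *(a) There is $\alpha\in(0,1/4)$ with the following property. Fix $p>0$, and put $\tau=N^{-\alpha}$ and $h=P_\tau g$. If $\varrho(\eta)\ge p$, then*
$$|\nabla_xh(\eta')-\nabla_xh(\eta)|+|\nabla_xh(\eta)-\nabla_yh(\eta)|\le C_p\tau\operatorname{Lip}g$$
*whenever $\eta'$ differs from $\eta$ at one site and $x,y$ lie in the same box of $\Pi$.*

*(b) Fix $r>0$. If $|x-y|=o(N)$, then $|\nabla_xP_rg(\eta)-\nabla_yP_rg(\eta)|=o(\operatorname{Lip}g)$, uniformly in $\eta$ and $g$.*

*Proof.* We first prove two bounds, valid whenever the hypothesis of Lemma 7 holds for the initial configurations involved.

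Let $x\ne y$ and $a,a',a''\in E$. Couple four processes whose initial values at $(x,y)$ range over $\{a,a'\}\times\{a'',*\}$. Define $\mathcal F$ and $q$ from the process $\eta_t$ that starts with $(a',*)$. Consider the alternating sum of $g$ over the four processes at time $\tau$.

The event that either of the two particles is read contributes $O(\tau\operatorname{Lip}g)$. Off this event, the sum vanishes unless both are alive. While alive, the particle $X$ from $x$ is not a star, so its path and survival are $\mathcal F$-measurable. The remaining contribution is therefore
$$\mathbb E\Big[1_{\{X\text{ alive}\}}\sum_zq_\tau(y,z)\nabla_z^{a''}G(\eta_\tau)\Big],\qquad G(\zeta)=g(\zeta^{X_\tau,a})-g(\zeta^{X_\tau,a'}).$$
Since $\|G\|_\infty\le2\operatorname{Lip}g$, (3.1) and Lemma 7(a) apply. Averaging over $a'$ gives
$$|\nabla_xP_\tau g(\eta^{y,a''})-\nabla_xP_\tau g(\eta^{y,*})|\le C\big(\tau+(p\tau)^{-C}n^{-1/2}\big)\operatorname{Lip}g.\tag{3.7}$$

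To compare the gradients at $x$ and $y$, first put stars at both sites, at the cost (3.7). Then (3.5), with $v=1_x-1_y$, gives
$$|\nabla_xP_\tau g-\nabla_yP_\tau g|\le C\big(\tau+(n\,\mathbb E|v_\tau|_2^2)^{1/2}\big)\operatorname{Lip}g.\tag{3.8}$$

For (a), Lemma 5(a) supplies the hypothesis of Lemma 7. Take $\sigma=N^{-1/2}$. Lemma 7(a) gives $\mathbb E|v_\sigma|_2^2\le CN^{-3d/4}$, and Lemma 7(b) then gives $n\,\mathbb E|v_\tau|_2^2\le C\tau^{-C}N^{-c}$. Choose $\alpha$ small enough that (3.7) and (3.8) are both $O(\tau\operatorname{Lip}g)$.

For (b), fix $\sigma$ and $\tau$, and apply (3.7) and (3.8) to $P_{r-\tau}g$. Now Lemma 5(b) supplies the hypothesis, from any initial configuration. Let $N\to\infty$, then $\sigma\to0$, and then $\tau\to0$. ∎

## 4. Linear response and contraction

We regard $x\mapsto\nabla_xg(\eta)$ as a step function $\nabla g(\eta)$, and write $[f]$ for the cell average of $f$. Keep $\tau=N^{-\alpha}$. In this section $e_T$ denotes a bound of the form $Ce^{CT}N^{-c}$.

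**Proposition 10.** *Fix $r>0$. For $T\ge r$ and every veiled $\eta$,*
$$\|\nabla P_TY_\varphi(\eta)-[U_T(\eta)^*\varphi]\|_1\le e_T\|\varphi\|_\infty.\tag{4.1}$$
*For every $g$ there is $u=u(g,\eta,T)$, with $\|u\|_\infty\le C\operatorname{Lip}g$, such that*
$$\|\nabla P_{T+\tau}g(\eta)-[U_T(\eta)^*u]\|_1\le e_T\operatorname{Lip}g.\tag{4.2}$$

*Proof.* Fix $Q\subset\Lambda$ and $a\in E$, and put $v=(a-\eta)1_Q$. It suffices to prove each estimate after pairing with $v$, uniformly in $Q$ and $a$. Indeed, we can then choose $Q$ according to signs, and the numbers $(a-\eta(x))\cdot w$, $a\in E$, control any vector $w\in\mathbb R_0^E$.

Let $\eta_t^x$ start from $\eta^{x,a}$ and use the same clocks as $\eta_t$. Define the total response
$$\Xi=\sum_{x\in Q}(\eta_T^x-\eta_T).$$
Then $|\Xi(y)|\le2|\mathcal D_y|$.

Select the sites of $Q$ independently with probability $\varepsilon$. Let $\eta_t^\varepsilon$ start from $\eta$ with the selected sites set to $a$. If no site of $\mathcal D_y$ is selected, then $\eta_T^\varepsilon(y)=\eta_T(y)$. If only $x$ is selected, then $\eta_T^\varepsilon(y)=\eta_T^x(y)$. Averaging over the selection gives
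$$\mathbb E_{\rm sel}\,\eta_T^\varepsilon(y)-\eta_T(y)=\varepsilon\,\Xi(y)+O(\varepsilon^2|\mathcal D_y|^2).$$

After unveiling, $\eta^\varepsilon_t$ and $\eta_t$ are copies of the original process, started from product laws with means $\eta+\varepsilon v$ and $\eta$. By Jensen's inequality, the first two bounds of Lemma 4 apply to the veiled processes. Taking $\varepsilon$ to be a small negative power of $N$, we obtain
$$\|\mathbb E\Xi-U_T(\eta)v\|_1+\mathbb E\|\Pi(\Xi-U_T(\eta)v)\|_1\le Ce^{CT}(\varepsilon+N^{-c}/\varepsilon)\le e_T.\tag{4.3}$$
Since $\langle v,\nabla P_TY_\varphi(\eta)\rangle=\langle\mathbb E\Xi,\varphi\rangle$, this proves (4.1).

For (4.2), let $\operatorname{Lip}g=1$ and $h=P_\tau g$. By Lemma 5(b), w.o.p. $\varrho(\eta_T)\ge p(r)$. On this event, change $\eta_T$ into $\eta_T^x$ one site at a time. With $Z_x$ the size of the cloud of $x$, we get
$$h(\eta_T^x)-h(\eta_T)=\sum_y(\eta_T^x(y)-\eta_T(y))\cdot\nabla_yh(\eta_T)+O(\tau Z_x^2).$$
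This follows from Proposition 9(a) if $Z_x\le N^{1/4}$, and is trivial otherwise. Sum over $x\in Q$, and use Proposition 9(a) again to replace $\nabla h$ by $\Pi\nabla h$:
$$\langle v,\nabla P_Th(\eta)\rangle=\mathbb E\langle\Xi,\Pi\nabla h(\eta_T)\rangle+O(e_T).$$
By (4.3), the right side is $\langle U_T(\eta)v,u\rangle+O(e_T)$ with $u=\mathbb E\,\Pi\nabla h(\eta_T)$. This $u$ does not depend on $Q$ or $a$. ∎

From now until the end of Section 6, also assume (S).

**Proof of Theorem 1(a).** By Lemma 2, $\|U_T^*u\|_\infty\le C\gamma(T)\operatorname{Lip}g$. The error in (4.2) is at most $Ce^{CT}\operatorname{Lip}g$ in $L^\infty$, so it is at most $e_T\operatorname{Lip}g$ in $L^2$ as well. This bounds $\operatorname{Av}P_{T+\tau}g$. Proposition 8 then gives, for all $T\ge0$,
$$\operatorname{Lip}P_Tg\le C(\gamma(T)+e^{CT}N^{-c})\operatorname{Lip}g.\tag{4.4}$$
Iterating with a large fixed $T$ proves (a). Since $\operatorname{osc}g\le Cn\operatorname{Lip}g$, the invariant law is unique. ∎

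We can also iterate (4.4) with steps of length at most $\varepsilon\log N$, where $\varepsilon$ is small enough that $e^{CT}N^{-c}\le e^{-\lambda T}$ on each step. Only boundedly many steps are needed to reach time $2t_N$. Hence
$$\operatorname{Lip}P_tg\le C(\log N)^{C\ell}e^{-\lambda t}\operatorname{Lip}g\qquad(t\le2t_N).\tag{4.5}$$

**Proof of the upper bound in Theorem 1(d).** For $0\le f\le1$ and $t\le2t_N$, Proposition 8 and (4.5) give
$$\operatorname{osc}P_{t+1}f\le Cn\operatorname{Lip}P_tP_1f\le C(\log N)^{C\ell}\sqrt n\,e^{-\lambda t}.\qquad∎$$

**Proof of Theorem 1(b).** Start from $\pi$, and apply Lemmas 2 and 4 conditionally on $\eta_0$. This gives $\|\mathbb E_\pi\eta-\bar\rho\|_1\le C\gamma(T)+e_T$. Take $T=\varepsilon\log N$ with $\varepsilon$ small.

Next, split the martingale $s\mapsto P_{t-s}g(\eta_s)$ into unit time intervals. By (2.4) and (a),
$$\operatorname{Var}_\eta g(\eta_t)\le Cn(\operatorname{Lip}g)^2\qquad\text{for all }\eta\text{ and }t.\tag{4.6}$$
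The jumps of this martingale are at most $C\operatorname{Lip}g$. So (2.5) gives the tail bound of (b) under every law $P_t(\eta,\cdot)$, with $g$ centred at its mean under that law. Letting $t\to\infty$ gives the bound for $\pi$. ∎

## 5. Gaussian fluctuations

The next proposition contains Theorem 1(c).

**Proposition 11.** *Let $\mu_N$ be either $\pi$ or $P_{s_N}(\eta^N,\cdot)$ with $s_N\to\infty$. Under $\mu_N$, the variable $n^{-1/2}(Y_\varphi-\mu_N(Y_\varphi))$ converges in law to $\mathcal N(0,\mathcal V(\varphi))$, and $\mathcal V(\varphi)<\infty$.*

*Proof.* Fix $T$, and shift time so that $\eta_T$ has law $\mu_N$. Apply Lemma 4 and (2.4) over a preceding interval of length $T'$. Let $N\to\infty$ and then $T'\to\infty$. By Lemma 2, for local $f$ and continuous $H$,
$$\frac1n\sum_xH(x/N)f_x(\eta_s)\longrightarrow\int_\Omega H\tilde f(\bar\rho)\quad\text{in }L^1(\mathbb P),\text{ uniformly for }s\in[0,T].\tag{5.1}$$

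*Step 1: reduction to a linear martingale.* Put $\varphi_t=e^{tA^*}\varphi$ and $w_t=F'(\bar\rho)^*\varphi_t$, and define
$$\varphi_t^N=S_t^N\varphi+\int_0^tS_{t-s}^Nw_s\,ds,\qquad g_t=P_tY_\varphi-Y_{\varphi_t^N}.$$
Then $\varphi_t^N$ is bounded and converges to $\varphi_t$ in $L^2$. Also $g_0=0$ and $\operatorname{Lip}g_t\le C_T$. In $(\partial_t-\mathcal L)Y_{\varphi_t^N}$ the stirring and reservoir terms cancel up to a constant, so $\operatorname{Lip}((\partial_t-\mathcal L)g_t)\le C_T$.

By (5.1), $\eta_s\to\bar\rho$ weakly in probability. Thus (4.1) and Lemma 2 give $\mathbb E\|\nabla g_{T-s}(\eta_s)\|_1\to0$ for $s<T$. By Lemma 3, the Dynkin martingale of $g_{T-s}(\eta_s)$ has variance $o(n)$. In other words,
$$Y_\varphi(\eta_T)-P_TY_\varphi(\eta_0)=M_T+o_{L^2}(\sqrt n),\tag{5.2}$$
where $M$ is the Dynkin martingale of $Y_{\varphi^N_{T-s}}(\eta_s)$. Its jumps are bounded.

*Step 2: the bracket.* We show that, in probability,
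$$\frac1n\int_0^T\Gamma(Y_{\varphi^N_{T-s}})(\eta_s)\,ds\longrightarrow\int_0^T\mathcal E(\varphi_t)\,dt.\tag{5.3}$$
For step functions $\psi$ we have $\Gamma(Y_\psi)/n\le C\langle\psi,(1-D\Delta_N+\kappa)\psi\rangle$, and the analogous continuum bound holds for $\mathcal E$. Let $R_J$ be the projection orthogonal to the first $J$ product eigenfunctions. The energy inequality for the heat equation bounds the time-integrated energy of $R_J\varphi^N$ by
$$C_T\Big(\|R_J\varphi\|_2^2+\int_0^T\|R_Jw_t\|_2^2\,dt\Big).$$
This vanishes as $N\to\infty$ and then $J\to\infty$. So we may replace $\varphi^N$ and $\varphi$ by their first $J$ modes. By Lemma 1(c), these converge uniformly together with their difference quotients.

The stirring and reaction terms in (5.3) now converge by (5.1). A face with $\theta>1$ contributes $O(N^{1-\theta})$. By (2.1), a face with $\theta<1$ contributes $O(N^{\theta-1})$.

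On a face with $\theta=1$, the contribution is linear in the values $\eta_s(x)$. It therefore suffices to show that, for smooth $h$ on the face and $t\le T$,
$$\int_0^tN^{1-d}\sum_{x\in\text{face}}h(x/N)\cdot\eta_s(x)\,ds\longrightarrow t\int_{\text{face}}h\cdot\bar\rho.\tag{5.4}$$
Choose a smooth $H$, supported near the face, that vanishes on the face and has inward derivative $h$. Apply Dynkin's formula to $n^{-1}\sum_xH(x/N)\cdot\eta(x)$. The increment and the martingale tend to zero. The boundary term is $D$ times the left side of (5.4), up to $o(1)$. By (5.1) and Green's formula, the bulk terms tend to
$$t\int_\Omega\big(D\Delta H\cdot\bar\rho+H\cdot F(\bar\rho)\big)=-Dt\int_{\text{face}}h\cdot\bar\rho.$$
This proves (5.4), and hence (5.3).

*Step 3: conclusion.* By the martingale central limit theorem, $M_T/\sqrt n$ converges to a centred Gaussian with variance $\int_0^T\mathcal E(\varphi_t)\,dt$. By (4.6), this variance is bounded in $T$. By (4.6) and Theorem 1(a), $\operatorname{Var}P_TY_\varphi(\eta_0)\le Cne^{-\lambda T}$. Let $T\to\infty$ in (5.2). ∎

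## 6. The lower bound and the profile

### 6.1 Memory of the initial condition

Let $A^*\psi=z\psi$ with $\operatorname{Re}z=-\lambda$. The eigenfunction $\psi$ is bounded and may be complex; we extend the pairing bilinearly. By Lemma 2,
$$\Big|\frac d{dt}\,e^{-zt}\langle\psi,\Phi_t\rho-\bar\rho\rangle\Big|\le Ce^{\lambda t}\gamma(t)^2\|\rho-\bar\rho\|_\infty^2.$$
Hence $I(\rho)=\lim_te^{-zt}\langle\psi,\Phi_t\rho-\bar\rho\rangle$ exists uniformly in $\rho$ and is weakly continuous. Moreover,
$$I(\rho)=\langle\psi,\rho-\bar\rho\rangle+O(\|\rho-\bar\rho\|_\infty^2).$$
Moving from $\bar\rho$ a short way towards a suitable profile shows that $I\not\equiv0$. Every profile is a weak limit of configurations, so $\max_\eta|I(\eta)|$ stays bounded away from zero.

The signal at time $t_N$ is much smaller than the error in Lemma 4. The next lemma tracks it nonetheless.

**Lemma 12.** *Fix $s$ and put $t=t_N+s$. Uniformly in $\eta$,*
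$$P_tY_\psi(\eta)-\pi(Y_\psi)=ne^{zt}(I(\eta)+o(1)).$$
*Under the hypothesis of Theorem 1(e), for every bounded $\varphi$,*
$$P_tY_\varphi(\eta)-\pi(Y_\varphi)=ne^{-\lambda t}\big(I(\eta)\langle\varphi,u_*\rangle+o(1)\big).$$

*Proof.* Choose $T\in[\varepsilon\log N,\varepsilon\log N+1)$ with $t-T$ an integer, where $\varepsilon$ is a small constant. Put $d_k=P_kY_\psi(\eta)-\pi(Y_\psi)$. Lemma 4 and Theorem 1(b) give $d_T=ne^{zT}(I(\eta)+o(1))$.

Let $R=P_1Y_\psi-e^zY_\psi$. By (4.1), for $k\ge1$ and any veiled $\zeta$, the gradient $\nabla P_kR(\zeta)$ is within $e_k$ in $L^1$ of the cell average of
$$U_k(\zeta)^*\big(U_1(\Phi_k\zeta)^*-e^{A^*}\big)\psi.$$
By Lemma 2, this function is bounded by $C\gamma(k)^2$. As in the proof of (4.4), for small $\varepsilon$,
$$\operatorname{Lip}P_TR\le C\gamma(T)^2+e_T\le CN^{-c}e^{-\lambda T}.$$
For $T\le k<t$, (4.5) now gives
$$|d_{k+1}-e^zd_k|=|P_kR(\eta)-\pi(R)|\le Cn(\log N)^CN^{-c}e^{-\lambda k}.$$
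Multiply by $e^{-z(k+1)}$ and sum the $O(\log N)$ terms. This proves the first claim.

For the second claim, by linearity we may assume $\langle\varphi,u_*\rangle=0$. Then $\|e^{kA^*}\varphi\|_\infty\le Ce^{-\lambda''k}$ for some $\lambda''\in(\lambda,2\lambda)$. By (2.3), the same bound holds for $U_k(\zeta)^*\varphi$. As above, $\operatorname{Lip}P_TY_\varphi\le CN^{-c}e^{-\lambda T}$. Then (4.5) gives $\operatorname{osc}P_tY_\varphi=o(ne^{-\lambda t})$. ∎

**Proof of the lower bound in Theorem 1(d).** Choose $\eta$ with $|I(\eta)|\ge c$. The means of $Y_\psi$ under $P_{t_N+s}(\eta,\cdot)$ and $\pi$ differ by at least $c\sqrt n\,e^{-\lambda s}$. Both variances are at most $Cn$, by (4.6). By Chebyshev's inequality, the total variation distance is at least $1-Ce^{2\lambda s}$. ∎

### 6.2 Proof of Theorem 1(e)

Take a sequence $\eta^N$, and pass to a subsequence along which $I(\eta^N)\to I_0$. Put $\mu=P_{t_N+s}(\eta^N,\cdot)$ and $X_\varphi=n^{-1/2}(Y_\varphi-\pi(Y_\varphi))$.

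By Proposition 11 and Lemma 12, any finite family of the $X_\varphi$ has Gaussian limits under both $\pi$ and $\mu$. The two limits have the same covariance. Their means are $0$ and $I_0e^{-\lambda s}\langle\varphi,u_*\rangle$. The total variation distance between Gaussians with the same covariance is attained on a half-space. Its supremum over finite families is therefore
$$\mathcal G(s)=\operatorname{erf}\big(\Theta|I_0|e^{-\lambda s}/\sqrt8\big).$$
So $\liminf\|\mu-\pi\|_{\rm TV}\ge\mathcal G(s)$. Taking $I_0\ne0$ and $s$ large, part (d) shows that $\Theta<\infty$. Also $\Theta>0$, because $\mathcal V(\psi)<\infty$.

For the upper bound, fix $r\in(0,1]$. Let $0\le f\le1$ be arbitrary, possibly depending on $N$, and put $g=P_{2r}f$. We show that $g$ is nearly a function of finitely many $X_\varphi$, with the same function under $\mu$ and $\pi$. Constants may now depend on $r$ and $s$.

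*Step 1: the gradient is smooth.* By Proposition 8, $\operatorname{Lip}P_rf\le Cn^{-1/2}$. Let $\zeta\to\bar\rho$ weakly. By (4.2) and Lemma 2, there are uniformly bounded functions $u$ such that
$$\|\sqrt n\,\nabla g(\zeta)-e^{rA^*}u\|_1\to0.$$
The profile $\bar\rho$ is smooth, by elliptic regularity. So the analytic semigroup $e^{rA^*}$ maps $L^\infty$ boundedly into $C^{2d}(\overline\Omega)$. By Proposition 9(b), the convergence above is then uniform on $\Omega$.

Fix a small $\delta>0$, and Taylor expand $e^{rA^*}u$ on cubes of side comparable to $\delta^{1/(2d)}$. This gives fixed test functions $\varphi_1,\dots,\varphi_J$, with $J\le C\delta^{-1/2}$ and $\|\varphi_j\|_\infty\le1$, such that for large $N$
$$\Big\|\sqrt n\,\nabla g(\zeta)-\sum_ja_j(\zeta)[\varphi_j]\Big\|_\infty\le C\delta,\qquad|a_j(\zeta)|\le C.\tag{6.1}$$
Write $X=(X_{\varphi_j})_{j\le J}$.

Choose sets $\mathcal B_N$ of configurations that shrink weakly to $\bar\rho$ and have probability $1-o(1)$ under both $\mu$ and $\pi$. Let $\operatorname{dist}$ be the Hamming distance. For $\eta\in\mathcal B_N$ and every $\eta'$,
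$$g(\eta')-g(\eta)\le C\delta n^{-1/2}\operatorname{dist}(\eta,\eta')+C|X(\eta')-X(\eta)|_1.\tag{6.2}$$
This is trivial if $\operatorname{dist}(\eta,\eta')>\sqrt n/\delta$. Otherwise, let $\zeta_\omega$ take each coordinate independently from $\eta'$ with probability $\omega$, and from $\eta$ with probability $1-\omega$. Then (6.1) applies to $\zeta_\omega$, and (6.2) follows from
$$g(\eta')-g(\eta)=\int_0^1\mathbb E\sum_x(\eta'(x)-\eta(x))\cdot\nabla_xg(\zeta_\omega)\,d\omega.$$

*Step 2: removing the other variables.* With the constants of (6.2), define for $y\in\mathbb R^J$
$$g_y(\eta)=\max_{\eta'}\big\{g(\eta')-C\delta n^{-1/2}\operatorname{dist}(\eta,\eta')-C|X(\eta')-y|_1\big\}.$$
By (6.2), $g(\eta)=g_{X(\eta)}(\eta)$ on $\mathcal B_N$. Also $\operatorname{Lip}g_y\le C\delta n^{-1/2}$, and $g_y$ is $C$-Lipschitz in $y$.

Put $\hat g(y)=\pi(g_y)$. By (4.5) with $\ell=0$, $|\mu(g_y)-\hat g(y)|\le C\delta$. The concentration bound proved in Section 4 gives, under both $\mu$ and $\pi$,
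$$\mathbb P\big(|g_y-\hat g(y)|>C\delta(1+k)\big)\le Ce^{-k}\qquad(k>0).$$

Under both laws $\limsup_N\mathbb E|X|_1\le CJ$. So $|X|_1\le J/\delta$ with probability $1-O(\delta)$. This ball has a $\delta$-net with at most $\exp(CJ\log(1/\delta))$ points. A union bound over the net shows that, with probability $1-O(\delta)-o(1)$ under both laws,
$$|g-\hat g(X)|\le C\delta J\log(1/\delta)\le C\delta^{1/3}.$$

*Step 3: conclusion.* Truncate $\hat g$ to $[0,1]$. It is Lipschitz uniformly in $N$, so the Gaussian limits of $X$ give
$$\limsup_N|\mu(g)-\pi(g)|\le\mathcal G(s)+C\delta^{1/3}.$$
Let $\delta\to0$. Since $f$ was arbitrary,
$$\limsup_N\|P_{t_N+s+2r}(\eta^N,\cdot)-\pi\|_{\rm TV}\le\mathcal G(s).$$
Replace $s$ by $s-2r$ and let $r\to0$. This completes the proof of Theorem 1. ∎

## 7. The sterile insect model

In this section $r$ is the release rate. Put $R=\rho_0+\rho_1$, $\mathbf R=(R,1-R)$, $w=(\rho_1,\rho_3)$ and $B(w)=2d(\lambda_1\rho_1+\lambda_2\rho_3)$. Equation (1.1) becomes
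$$\partial_tR=D\Delta R+1-(1+r)R,\qquad\partial_tw=D\Delta w+Mw+B(w)(\mathbf R-w),$$
where
$$M=\begin{pmatrix}-1-r&1\\r&-2\end{pmatrix},\qquad\mathbf R-w=(\rho_0,\rho_2)\ge0.$$

### Proof of Theorem 2(a)

Assumption (N) is immediate. A stationary profile $(\bar R,\bar w)$ exists by Schauder's theorem. Indeed, for large $k$, the map sending $\rho$ to the solution of $(k-D\Delta)\rho'=k\rho+F(\rho)$, with the given boundary conditions, is compact and preserves profiles.

Since $F_a\ge-C\rho_a$, every solution satisfies $\rho_a(t)\ge c(1-S_11)\ge c'$ for $t\ge1$, by Lemma 1(d). Thus $\bar w$ is bounded below, and $B(w)\ge2\omega$ for $t\ge1$, for some $\omega\in(0,1)$.

Put $y=R-\bar R$ and $z=w-\bar w$. Then $|y|\le e^{-(1+r)t}$, and
$$\partial_tz=\mathcal Cz-B(w)z+B(w)(y,-y),\qquad\mathcal Cz:=D\Delta z+Mz+B(z)(\bar{\mathbf R}-\bar w).$$
The operator $\mathcal C$ has nonnegative off-diagonal coefficients, so this system obeys the comparison principle. Moreover $\mathcal C\bar w=0$, and $\bar w$ is a supersolution for the homogeneous boundary conditions. For large $C$, therefore, $Ce^{-\omega t}\bar w$ is a supersolution for both $z$ and $-z$ on $t\ge1$. This proves global attraction.

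The linearized equation is the same system with $B(w)$ replaced by $B(\bar w)$. The same comparison gives $\lambda\ge\omega>0$. ∎

### Proof of Theorem 2(b)

Here we use only the parts of Section 2 that do not require (S).

*The equation.* Let $e=(1,r)/(1+r)$, so that $Me=-e$ and $B(e)=\mathcal R$. For any $\delta>0$ we have $(1-\delta)e\le\mathbf R\le(1+\delta)e$ at large times. So $a(t)e$ is a supersolution, respectively a subsolution, when
$$a'=a\big(\mathcal R(1\pm\delta-a)-1\big).$$
Comparison applies because the difference $z=w-ae$ has reaction term $Mz+B(z)(\mathbf R-w)-B(ae)z$, whose off-diagonal coefficients are nonnegative.

If $\mathcal R\le1$, it follows that $\Phi_t\rho\to\rho_*$ uniformly over all profiles. If $\mathcal R>1$, the convergence is uniform over profiles whose wild mass is at least any fixed $\varepsilon>0$.

By Lemma 4, this settles the case $\mathcal R\le1$. For $\mathcal R>1$, let $Z$ be the number of sites containing wild insects. It remains to find $\varepsilon>0$ with $\pi(Z<\varepsilon n)\to0$.

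**Claim.** *There are $T,\varepsilon,c>0$ such that $\mathbb P(Z_T\ge2Z_0)\ge c$ whenever $1\le Z_0\le\varepsilon n$.*

Assume the claim. The reservoirs supply a wild insect at time $1$ with probability at least $N^{-C}$. After $O(\log N)$ doublings, the process reaches $\{Z\ge\varepsilon n\}$ with probability at least $N^{-C}$.

We may take $\varepsilon$ smaller than half the wild mass of $\rho_*$. By the convergence above, Lemma 4, (2.4) and (2.5), there is a constant $T_1$ with the following property. Started in $\{Z\ge\varepsilon n\}$, the process is in that set w.o.p. at any given time in $[T_1,2T_1]$.

So, over a time $C\log N$, the process enters this set from any state with probability at least $N^{-C}$, and leaves it with probability $N^{-\infty}$. Stationarity gives $\pi(Z<\varepsilon n)=N^{-\infty}$.

*Proof of the claim.* The sterile coordinate is autonomous, and given it, the wild coordinate is attractive. We may therefore suppress the arrival of wild insects from the reservoirs. Then $\mathbb EZ_t^2\le C_TZ_0^2$ for $t\le T$. By the Paley–Zygmund inequality, it suffices to show $\mathbb EZ_T\ge3Z_0$.

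Let $\mathbf x(t)$ be the vector of expected numbers of sites in states $1$ and $3$. Then
$$\mathbf x'=M\mathbf x+\text{births}+\text{reservoir terms}.$$
The probabilities that sites are wild are dominated by the mean of a branching random walk. So the reservoir terms are $O(N^{1-\min\theta_\pm}t^{-1/2}Z_0)$, and their integral is $o(Z_0)$. In particular $|\mathbf x(t)|_1\ge(e^{-t}-o(1))Z_0$.

To bound the births from below, fix a small $\sigma>0$ and condition on $\eta_{t-\sigma}=\zeta$. Follow a wild particle from $x_0$ under the stirring, and fix a unit vector $\mathbf u$. The probability that its neighbour in direction $\mathbf u$ at time $t$ started in $\{\zeta=j\}$ is
$$\sum_xp_\sigma(x,x_0)\,p_\sigma1_{\{\zeta=j\}}(x+\mathbf u)+o(1).\tag{7.1}$$
To see this, sum the error (2.6) over the pairs $(x,x+\mathbf u)$. Use the symmetry of the two-particle kernel and the standard bound
$$\sum_{x\sim y}|p_s(x,x_0)-p_s(y,x_0)|\le C(1+N^2s)^{-1/2}.$$
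The resulting integral is the one in the proof of Lemma 4, and it is $o(1)$.

W.o.p., every stirring path spends time at most $N^{-1}\log^2N$ on the faces during this interval. So the two particles are updated with probability $O(\sigma)+o(1)$.

Choose $\delta>0$ with $(1-\delta)\mathcal R>1$, then $\sigma$ small and $T_0$ large. Let $T_0\le t\le T$, and take $\varepsilon$ small depending on $\sigma$ and $T$. Apply Lemma 4 to the sterile coordinate, and Markov's inequality to the event $Z_{t-\sigma}>\sqrt\varepsilon\,n$. Except with probability $C_T\sqrt\varepsilon+o(1)$,
$$\big(p_\sigma1_{\{\zeta=0\}},\,p_\sigma1_{\{\zeta=2\}}\big)\ge(1-\delta/2)e\quad\text{everywhere}.$$
Bound the contribution of the exceptional event by Cauchy–Schwarz. Also $|\mathbf x(t)-\mathbf x(t-\sigma)|\le C\sigma|\mathbf x(t)|+o(Z_0)$. Then (7.1) gives, componentwise on $[T_0,T]$,
$$\mathbf x'\ge M\mathbf x+(1-\delta)B(\mathbf x)e-\big(C_T\varepsilon^{1/4}+o(1)\big)Z_0.$$
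The matrix on the right has positive off-diagonal entries. It has the positive eigenvector $e$, with eigenvalue $(1-\delta)\mathcal R-1>0$. Taking $T$ large, then $\varepsilon$ small and then $N$ large gives $\mathbb EZ_T\ge3Z_0$. ∎

We have not treated equations with several stable states, for which large deviations are expected to select the limit (see [12] for $d=1$), nor mixing in the critical case $\lambda=0$.
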